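\documentclass{amsart}
\usepackage[hmargin=2.1cm,vmargin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{Theorem~#1.}\itshape\ }{\par\medskip}

\title{Every $7$-Connected Graph Has a $K_6$-Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Mader from 1968, every $8$-connected graph has a $K_6$-minor, while there are $6$-connected apex graphs, and these have none. J{\o}rgensen's conjecture predicts that the true threshold is $7$. This was known for sufficiently large graphs. We prove it for all graphs: every $7$-connected graph has a $K_6$-minor. The proof first determines how the triangles and $4$-cycles of a counterexample can overlap, using rooted $K_4$-minors and Mader's theorem on disjoint paths. It then uses the matching polytope to find a matching whose contraction leaves more edges than Mader's extremal bound allows.
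\end{abstract}

\maketitle

\section{Introduction}

How highly connected can a graph with no $K_6$-minor be? A graph is \emph{apex} if it has a vertex whose deletion leaves a planar graph. Apex graphs have no $K_6$-minor, and adding a universal vertex to the icosahedron gives one that is $6$-connected. The central open problem on $K_6$-minors, due to J{\o}rgensen~\cite{Jorgensen1994}, says that there are no other $6$-connected examples.

\begin{conjecture}[J{\o}rgensen]\label{conj:jorgensen}
A $6$-connected graph either has a $K_6$-minor or is apex.
\end{conjecture}

An apex graph has a vertex of degree at most six. So Conjecture~\ref{conj:jorgensen} predicts that connectivity seven forces a $K_6$-minor. Mader~\cite{Mader1968} proved that an $n$-vertex graph with no $K_6$-minor has at most $4n-10$ edges, which shows that connectivity eight suffices. Kawarabayashi, Norine, Thomas, and Wollan~\cite{KNTW2018} proved Conjecture~\ref{conj:jorgensen}, and with it the prediction, for graphs of sufficiently large order. Our main result removes the assumption on the order from the prediction, and so determines the exact connectivity that forces a $K_6$-minor.

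\begin{restated}{\ref{thm:main}}
Every $7$-connected graph has a $K_6$-minor.
\end{restated}

In particular, a counterexample to Conjecture~\ref{conj:jorgensen} must have connectivity exactly six. Since $K_6$ has no linkless embedding in $3$-space~\cite{ConwayGordon1983}, it also follows that no $7$-connected graph has one.

A $7$-connected graph may have only $7n/2$ edges, so Mader's bound does not apply to it directly. Suppose, however, that we can contract a perfect matching and lose only three edges per contraction on average. The result has $n/2$ vertices and $2n$ edges, and now the bound does apply. Edges are lost through triangles and $4$-cycles, so we need to control these. We show that in a counterexample, roughly speaking, each edge lies in at most three independent short cycles, and edges attaining this number are seldom close to each other. One configuration cannot be excluded locally. It is an induced $4$-cycle together with a vertex adjacent to three of its vertices, which we call a \emph{special square} with a \emph{hub}. For these we prove a global bound.

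\begin{restated}{\ref{thm:three}}
A $7$-connected graph with no $K_6$-minor does not contain three disjoint sets, each consisting of a special square and one of its hubs.
\end{restated}

The remaining obstacle is an edge in three triangles, whose contraction loses four edges. There may be linearly many such edges. We give them weight zero and restore the lost weight locally at their ends. Edmonds' theorem on weighted matchings then supplies the required matching. The total loss from all exceptional configurations is smaller than the constant $10$ in Mader's bound.

This work was prompted by Kawarabayashi and Simon~\cite{KS2026}, who propose to attack Conjecture~\ref{conj:jorgensen} through configurations on four roots. They use such configurations to find a $K_6^-$-minor in every non-planar $5$-connected graph, a result also implied by a theorem of Lo~\cite{Lo2026}. We too work with four roots, but we do not use their frame theorem. Three of our ideas come from Robertson, Seymour, and Thomas~\cite{RST1993}: bounding the number of triangles on an edge by rooted $K_4$-minors, linking three cliques by Mader's theorem on disjoint paths, and contracting a large matching. They apply these to a minimal counterexample to Hadwiger's conjecture, where coloring reductions are available. The clique-linking method was developed further in~\cite{KT2005,KLNZ2005}, and Theorem~\ref{thm:three} adapts it to subdivided cliques.

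Theorem~\ref{thm:main} is also the $7$-connected case of the conjecture that minimum degree seven forces a $K_6$-minor~\cite{BJW2011,CSSS2024}. When short cycles are forbidden, more is known: a $K_6$-minor exists in bipartite graphs of minimum degree six~\cite{CSSS2024} and in $6$-connected graphs of girth at least six~\cite{AK2010}. The recent extremal theorems for $5$-connected graphs~\cite{DNR2026,Erginsoy2026} require $4n-O(1)$ edges and do not reach our density.

Section~\ref{sec:prelim} states the known results that we use. Section~\ref{sec:structure} studies the short cycles of a counterexample and proves Theorem~\ref{thm:three}. Section~\ref{sec:minor} constructs the matching and proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and parallel edges created by a contraction are deleted. We write $e(G)$ for the number of edges, $d(v)$ for the degree of $v$, and $N[v]=N(v)\cup\{v\}$. For a vertex set $K$, the set of vertices outside $K$ with a neighbor in $K$ is $N(K)$. Two disjoint sets are \emph{adjacent} if an edge joins them. A \emph{$k$-separator} is a set of $k$ vertices whose deletion disconnects the graph. If $N$ is a $7$-separator of a $7$-connected graph $G$, then each component of $G-N$ is adjacent to every vertex of $N$. A $K_r$-minor is given by $r$ disjoint, connected, pairwise adjacent \emph{branch sets}. It is \emph{rooted} at an $r$-set $Z$ if each branch set meets $Z$.

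Let $uv$ be an edge. A \emph{tip} of $uv$ is a common neighbor of $u$ and $v$, and $t(uv)$ is the number of tips. A \emph{rung} of $uv$ is an edge $u'v'$ disjoint from $uv$ such that $uu'$ and $vv'$ are edges. A \emph{connector} of $uv$ is a tip or a rung, regarded as a set of one or two vertices.

A \emph{square} is an induced $4$-cycle. A \emph{hub} of a square is a vertex adjacent to at least three of its vertices. A square is \emph{special} if it has a hub, and \emph{ordinary} otherwise. Two edges of a matching \emph{conflict} if they are opposite edges of a square.

\begin{lemma}\label{lem:contract}
If a matching $M$ of $G$ has $c$ conflicting pairs, then $e(G)-e(G/M)\le |M|+\sum_{f\in M}t(f)+c$.
\end{lemma}

\begin{proof}
Besides $M$, we lose one edge for each unmatched tip of an edge of $M$. We also lose $k-1$ edges for each two edges of $M$ joined by $k\ge2$ edges. Two such edges either conflict or have, between them, at least $k-1$ tips on each other.
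\end{proof}

\begin{lemma}[Mader~\cite{Mader1968}]\label{lem:mader}
A graph with $n\ge4$ vertices and no $K_6$-minor has at most $4n-10$ edges.
\end{lemma}

\begin{lemma}[Fabila-Monroy and Wood~\cite{FW2013}]\label{lem:web}
Let $H$ be a graph with no $K_4$-minor rooted at a $4$-set $Z$.
\begin{itemize}
\item[(a)] There is a set $V_0\supseteq Z$ such that $e(H[V_0])\le 3|V_0|-7$ and each component of $H-V_0$ has at most three neighbors.
\item[(b)] If $H$ is $3$-connected, then $V_0$ can be chosen so that $H[V_0]$ is a spanning subgraph of a plane graph $H_0$ with the following properties. The outer face is bounded by an induced cycle on $Z$, all other faces are triangles, and every triangle bounds a face. The neighbors of each component of $H-V_0$ form a triangle of $H_0$.
\end{itemize}
\end{lemma}

Part (a) is read off from the six classes of obstructions in the main theorem of~\cite{FW2013}. Part (b) is their theorem that $H$ is a spanning subgraph of a web. The outer cycle has no chord, as the ends of a chord would separate $H$.

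In case (b) we call $H_0$ the \emph{core}, the vertices of $Z$ the \emph{roots}, and the other vertices of $H_0$ \emph{inner}. A component of $H-V_0$ is a \emph{pocket}, and its three neighbors form its \emph{base}. A base contains at most two roots. The \emph{curvature} of a vertex $v$ of the core is $6-d_{H_0}(v)$ if $v$ is inner, and $4-d_{H_0}(v)$ if $v$ is a root. By Euler's formula,
\begin{equation}\label{eq:euler}
\text{the total curvature of the core is }6.
\end{equation}
Since every triangle bounds a face, an inner vertex has curvature at most $2$. The curvature of a root is $2$ minus its number of inner neighbors, and is at most $1$.

\begin{lemma}[Wood and Linusson~\cite{WL2010}]\label{lem:k3}
If a graph $J$ has no $K_3$-minor rooted at a $3$-set $Z$, then there is a vertex $s$ such that each component of $J-s$ contains at most one vertex of $Z$.
\end{lemma}

\begin{lemma}[Robertson, Seymour, and Thomas~\cite{RST1993}; see also~\cite{KLNZ2005}]\label{lem:rst}
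If a $6$-connected non-apex graph contains three $K_4$-subgraphs, any two of which share at most two vertices, then it has a $K_6$-minor.
\end{lemma}

\begin{lemma}[Mader~\cite{Mader1978}, in the form of~\cite{RST1993}]\label{lem:paths}
Let $L_1,\dots,L_r$ be disjoint vertex sets of a graph $J$, and call a path \emph{good} if its ends lie in two different sets $L_i$. If there are no $k$ disjoint good paths, then there are a set $W$, a partition $Y_1,\dots,Y_m$ of $V(J)\setminus W$, and sets $X_j\subseteq Y_j$ such that
\begin{itemize}
\item $|W|+\sum_j\lfloor |X_j|/2\rfloor<k$;
\item $X_j$ contains each vertex of $Y_j$ that lies in some $L_i$ or has a neighbor outside $W\cup Y_j$;
\item every good path disjoint from $W$ has an edge with both ends in one set $Y_j$.
\end{itemize}
\end{lemma}

\begin{lemma}[Edmonds~\cite{Edmonds1965}; Cunningham and Marsh~\cite{CM1978}]\label{lem:edmonds}
Let $g$ be a nonnegative rational function on the edges of a graph. The maximum of $\sum_{f\in M}g(f)$ over all matchings $M$ equals the minimum of
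\[
\sum_v\pi_v+\sum_U\lambda_U\frac{|U|-1}{2}
\]
over all $\pi,\lambda\ge0$ satisfying $\pi_u+\pi_v+\sum_{U\ni u,v}\lambda_U\ge g(uv)$ for every edge $uv$. Here $U$ ranges over the vertex sets of odd size at least three. The minimum is attained by a solution in which any two sets $U$ with $\lambda_U>0$ are nested or disjoint.
\end{lemma}

\section{The Structure of Short Cycles}\label{sec:structure}

For the rest of the paper, $G$ is a $7$-connected graph with $n$ vertices and no $K_6$-minor. Put $\xi=\sum_v(d(v)-7)$, so that $e(G)=(7n+\xi)/2$. Lemma~\ref{lem:mader} gives $n\ge\xi+20$. Hence every connected set $X$ of $k$ vertices satisfies
\begin{equation}\label{eq:dense}
e(G-X)\ \ge\ \frac{7n+\xi}{2}-(7k+\xi)+(k-1)\ \ge\ 3(n-k)+9-3k .
\end{equation}

\subsection{Books}

\begin{lemma}\label{lem:cut}
No $7$-separator $N$ contains an edge $uv$ and four further vertices that are each adjacent to $u$ or $v$.
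\end{lemma}

\begin{proof}
Let $Z$ be these four vertices and $o$ the remaining vertex of $N$. Divide the components of $G-N$ into two nonempty groups, with vertex sets $Y_1$ and $Y_2$, and let $J_i=G[Y_i\cup Z\cup\{o\}]$. A $K_4$-minor of $J_i$ rooted at $Z$ would form a $K_6$-minor with $\{u,v\}$ and a component from the other group. So Lemma~\ref{lem:web}(a) applies to $J_i$.

No component of $J_i-V_0$ meets $Y_i$, for its vertices in $Y_i$ would have at most six neighbors in $G$. Thus either $V_0=V(J_i)$, or $V_0$ omits only $o$ and $o$ has degree at most three in $J_i$. In both cases $e(J_i)\le3(|Y_i|+5)-7$. Adding the two bounds gives $e(G-\{u,v\})\le3(n-2)+1$, contrary to \eqref{eq:dense}.
\end{proof}

\begin{definition}[Book]
A \emph{book} consists of six disjoint connected sets: two adjacent \emph{covers} $X_1,X_2$, and four \emph{pages}, each adjacent to both covers. We write $X=X_1\cup X_2$. We write $H$ for the graph obtained from $G-X$ by contracting each page to a root.
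\end{definition}

Since $G$ has no $K_6$-minor, $H$ has no $K_4$-minor rooted at its roots. So when $H$ is $3$-connected, it has a core. Suppose that each page has at most two vertices, and let $v$ be an uncontracted vertex of the core lying in no base. If $v$ has $m$ neighbors in $X$ and is a tip of $r$ two-vertex pages, then its degree in the core is at least $7-m-r$. Hence
\begin{equation}\label{eq:curv}
\text{the curvature of $v$ is at most $m+r-1$ if $v$ is inner, and at most $m+r-3$ if $v$ is a root.}
\end{equation}

\begin{lemma}\label{lem:book}
Suppose that $|X|\le4$ and all four pages of a book are single vertices. Then $|X|=4$, the graph $H$ has a pocket, and $X\cup T$ is a $7$-separator for each base $T$.
\end{lemma}

\begin{proof}
The graph $H=G-X$ is $3$-connected, and by \eqref{eq:dense} it is not planar. So it has a pocket. For each base $T$, the set $X\cup T$ separates a pocket from a root, and so has at least seven vertices.
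\end{proof}

In particular, $t(e)\le3$ for every edge $e$, and
\begin{equation}\label{eq:path}
\text{if $zsy$ is a path, then at most three other vertices are adjacent both to $z$ and to $\{s,y\}$.}
\end{equation}
So nonadjacent vertices have at most four common neighbors. It follows that
\begin{equation}\label{eq:eleven}
|N[u]\cup N[v]|\ge11\quad\text{for all distinct vertices }u,v.
\end{equation}

\begin{lemma}\label{lem:connectors}
No edge has four disjoint connectors. In particular, an edge with three tips lies in no square.
\end{lemma}

\begin{proof}
Four disjoint connectors of $uv$ are the pages of a book with covers $\{u\}$ and $\{v\}$. A separator of $H$ of size at most two would give a separator of $G$ of size at most six, so $H$ is $3$-connected. A pocket needs seven neighbors in $G$, so these would include $u$, $v$ and two rungs. By Lemma~\ref{lem:cut} there is therefore no pocket.

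Let $r$ of the connectors be rungs. At most four pairs of roots are adjacent, so Lemma~\ref{lem:contract} gives
\[
e(G-\{u,v\})\le 3(n-2-r)-7+r+3r+4\le3(n-2)+1,
\]
contrary to \eqref{eq:dense}.
\end{proof}

\begin{lemma}\label{lem:onerung}
Let $zsy$ be a path such that $sy$ has at most one tip other than $z$. Let $b,b'$ be common neighbors of $z$ and $y$, let $c$ be a tip of $zs$, and let $rr'$ be a rung of $zs$. Then the vertices $z,s,y,b,b',c,r,r'$ are not all distinct.
\end{lemma}

\begin{proof}
Otherwise we have a book with covers $\{z\},\{s,y\}$ and pages $\{b\},\{b'\},\{c\}$ and $R=\{r,r'\}$. Let $\rho$ be the root obtained from $R$. Since $G$ is $7$-connected, $H$ is $3$-connected, every base contains $\rho$, and every pocket is adjacent to all vertices of $X\cup R$. By Lemma~\ref{lem:cut}, applied to $zs$, the other two vertices of a base are inner.

Suppose that there are three pockets. Two of them, $K_1$ and $K_2$, are joined by a path in $H-\rho$ that avoids the third, $K_3$. Add the interior of this path to $K_1$. Then $\{z\}$, $\{s\}$, $R$, $\{y\}\cup K_3$, $K_1$, $K_2$ form a $K_6$-minor. So there are at most two pockets. If there are two, then $b$ is not adjacent to $R$. Otherwise we could use $\{y,b\}$ as the fourth branch set and join the two pockets in $H-\{\rho,b\}$. The same holds for $b'$.

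Let $D$ be the set of inner vertices lying in bases. Let $a$ be the number of roots that are tips of $rr'$, and let $a'$ be the number of inner tips of $rr'$ outside $D$. Since $\rho$ is adjacent to only two roots, $a\le2$. By the previous paragraph, $|D|+a\le5$.

The vertices of $D$ have total curvature at most $2|D|$, and $\rho$ has curvature at most $2-|D|-a'$. By \eqref{eq:path}, each inner vertex has at most one neighbor in $X$ and each of $b,b',c$ has two, except that the tip of $sy$ may have one more. So by \eqref{eq:curv} the remaining vertices contribute at most $a+a'-3+1$. The total curvature is at most $|D|+a\le5$, contrary to \eqref{eq:euler}.
\end{proof}

The next lemma allows us to handle books with $|X|=4$. Its proof turns a pocket into a page of a smaller book.

\begin{lemma}\label{lem:side}
Let $\{\alpha\},\{\beta\},F$ be disjoint connectors of an edge $uv$. Let $N\supseteq\{u,v\}\cup F$ be a $7$-separator, and let $K$ be a component of $G-N$. Suppose that either $F$ is a rung of which neither $\alpha$ nor $\beta$ is a tip, or $F$ is a vertex with at least two neighbors outside $K\cup\{u,v\}$. Then $\alpha$ or $\beta$ lies in $K\cup N$.
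\end{lemma}

\begin{proof}
Suppose that both lie in $Y=V(G)\setminus(K\cup N)$. By \eqref{eq:eleven}, $|Y|\ge4$. Hence, by $7$-connectivity,
\begin{itemize}
\item[(H)] any $a\le4$ vertices of $N$ have together at least $a$ neighbors in $Y$.
\end{itemize}
Let $\Delta=N\setminus(\{u,v\}\cup F)$. Let $J$ be obtained from $G-\{u,v\}$ by contracting $F$ to a vertex $\varphi$ and $K$ to a vertex $\omega$. We also have:
\begin{itemize}
\item[(S)] if $C$ is a set of at most two vertices of $J-\omega$, then $Y\setminus C$ lies in one component of $J-\omega-C$.
\end{itemize}
Indeed, suppose that two components meet $Y$, in sets $Y_1$ and $Y_2$. Consider the sum $|N_G(Y_1)|+|N_G(Y_2)|$. The vertices $u,v$ contribute at most four to it, the set $\Delta\cup F$ contributes at most five, and each vertex of $C$ contributes at most two more. So the sum is at most $13$, contrary to $7$-connectivity.

A separator of $J$ of size at most two must contain $\omega$. By (S) and (H), it leaves just two components, and one of these is a single vertex of $N$ whose only neighbors in $J$ are $\omega$ and one vertex of $Y$. By the assumption on $F$, this vertex lies in $\Delta$. Contract all such vertices into $\omega$. The resulting graph $H$ is $3$-connected, and it belongs to a book with covers $\{u\},\{v\}$ and roots $\alpha,\beta,\varphi,\omega$.

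By $7$-connectivity every base contains $\omega$. A base therefore omits $\alpha$ or $\beta$, and (S) shows that no pocket meets $Y$. Thus the core contains $Y$ and all but $a$ vertices of $\Delta$, say. Each of these $a$ vertices has at most two neighbors in $Y$, and these neighbors are adjacent to $\omega$ in the core. So the vertices of $Y$ lose at most $2a$ edges to $\Delta$, and by (H) they gain at least $a$ edges to $\omega$. This raises their total curvature by at most $a$.

The vertex $\omega$ and the other vertices of $\Delta$ have total curvature at most $2+|\Delta|-a$. The vertex $\varphi$, with one unit added for each tip of $F$ in $Y$ if $F$ is a rung, contributes at most $|F|$. By Lemma~\ref{lem:connectors}, the only tips of $uv$ in $Y$ are $\alpha$ and $\beta$. So apart from the corrections already counted, $Y$ contributes at most $-2$. The total curvature is at most $|\Delta|+|F|=5$, contrary to \eqref{eq:euler}.
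\end{proof}

\subsection{Squares and spines}

Two squares containing an edge $e$ are \emph{independent} (at $e$) if their edges opposite to $e$ are disjoint. By Lemma~\ref{lem:connectors}, $e$ lies in at most $3-t(e)$ pairwise independent squares. A square is \emph{unstable} if it is ordinary and has an edge with two tips.

\begin{lemma}\label{lem:unstable}
Let $C$ be an unstable square.
\begin{itemize}
\item[(a)] At each of its edges, $C$ is independent of every other square.
\item[(b)] Only one edge of $C$ has two tips.
\end{itemize}
\end{lemma}

\begin{proof}
Write $C=xawb$ with $t(xa)=2$. If (a) fails, some vertex $c$ outside $C$ is adjacent to two opposite vertices, say to $a$ and $b$. As $C$ is ordinary, $c$ is not a tip of $xa$. Then $c$, $w$ and the two tips of $xa$ contradict \eqref{eq:path} for the path $axb$.

Suppose that two edges $e,e'$ of $C$ have two tips each. These four tips are distinct, as $C$ is ordinary. They are the pages of a book whose covers are the two components of $C-\{e,e'\}$. Lemma~\ref{lem:book} gives a pocket, with base $T$. Apply Lemma~\ref{lem:side} to $e$, with $F$ the opposite edge of $C$. It shows that $T$ contains a tip of $e$. Likewise $T$ contains a tip of $e'$. Now an edge of $C$ meeting both $e$ and $e'$ contradicts Lemma~\ref{lem:cut}.
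\end{proof}

\begin{definition}[Spine]
A \emph{spine} is an edge that has three tips and lies in no $K_4$. We write $\sigma(v)$ for the number of spines incident with $v$.
\end{definition}

The tips of a spine are pairwise nonadjacent. So \eqref{eq:path} gives
\begin{equation}\label{eq:tip}
t(zs)\le2\ \text{ and }\ t(z's)\le2\quad\text{for every tip $s$ of a spine $zz'$.}
\end{equation}

\begin{lemma}\label{lem:spine}
Let $zz'$ be a spine with tips $s,s_2,s_3$.
\begin{itemize}
\item[(a)] No spine $ss'$ has $z$ as a tip.
\item[(b)] If $t(zs)=1$ and $s'\in N(z)\setminus\{z',s,s_2,s_3\}$, then $s$ and $s'$ have at most one common neighbor other than $z$.
\item[(c)] If $t(zs)=1$ and $d(z)=7$, then $zs$ does not lie in two independent ordinary squares.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Proof of (a).}
Otherwise $s_2$, $s_3$ and the two other tips of $ss'$ are distinct. They are the pages of a book with covers $\{z,s'\}$ and $\{z',s\}$. Lemma~\ref{lem:book} gives a pocket, with base $T$. By Lemma~\ref{lem:side}, applied to $zz'$ with $F=\{s\}$ and to $ss'$ with $F=\{z\}$, the base $T$ contains two roots. Then $zs$ contradicts Lemma~\ref{lem:cut}.

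\emph{Proof of (b).}
Let $w,c$ be two such common neighbors. Neither is adjacent to $z$, as $t(zs)=1$. Consider the book with covers $\{z,s'\},\{z',s\}$ and roots $s_2,s_3,w,c$. By Lemma~\ref{lem:side}, applied to $zz'$ with $F=\{s\}$, each base contains $s_2$ or $s_3$. By Lemma~\ref{lem:cut}, applied to $zs$, it contains no second root.

Suppose that there are two pockets $K,K'$, with bases $T,T'$. Let $A$ be the union of the components of $H-(K\cup K')$ containing $s_2$ or $s_3$, and let $B$ be the union of the others. If a component $C$ in $A$ contains $w$ or $c$, we may assume that it is adjacent to $K'$. Then $\{z\}$, $\{z'\}$, $\{s\}$, $\{s'\}\cup K$, $K'$, $C$ form a $K_6$-minor. So $w\in B$.

Each of $T,T'$ has at least two vertices in one of $A,B$. Delete its remaining vertex if that vertex lies in the other. We delete at most two vertices, and $w$ is then separated from what remains of $A$. As $H$ is $3$-connected, nothing remains of $A$. So $A=\{s_2,s_3\}$, and we may assume that $T\cap A=\{s_2\}$ and $T'\cap A=\{s_3\}$. But then all neighbors of $s_2$ in $H$ lie in $K$, and $T\setminus\{s_2\}$ separates $H$.

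Hence there is exactly one pocket. Its base has total curvature at most $0+2+2$. We count the vertices outside $X$ with several neighbors in $X$. Only $s_2,s_3$ are adjacent to $z$ and $z'$, and none is adjacent to $z$ and $s$. By Lemma~\ref{lem:connectors}, any vertex adjacent to $z'$ and $s'$ is $s_2$ or $s_3$. By \eqref{eq:path} and \eqref{eq:tip}, at most one is adjacent to $z$ and $s'$, at most one to $z'$ and $s$, and at most one besides $w,c$ to $s$ and $s'$. So by \eqref{eq:curv} the total curvature is at most $4-3+3$, contrary to \eqref{eq:euler}.

\emph{Proof of (c).}
Let $R,R'$ be the edges opposite to $zs$ in two such squares. As the squares are ordinary, neither $s_2$ nor $s_3$ is an end or a tip of $R$ or $R'$. Consider the book with covers $\{z\},\{z',s\}$ and pages $\{s_2\},\{s_3\},R,R'$, and let $\rho,\rho'$ be the last two roots. The only possible separator of $H$ of size at most two is $\{\rho,\rho'\}$, and Lemma~\ref{lem:cut} excludes it. So $H$ is $3$-connected.

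Every base contains $\rho$ or $\rho'$. At most one triangle of the core contains both, and its third vertex is inner. If a base contains only one of them, then it comes from a $7$-separator containing $X$. Its other two vertices are then inner by Lemma~\ref{lem:cut}, and its pocket contains a neighbor of $z$. There is at most one such pocket, because $z$ has only one neighbor outside the book.

So $\rho$, $\rho'$ and the inner vertices in bases contribute at most $4+2$ to the curvature. This includes the terms $r$ in \eqref{eq:curv}, since each inner tip of $R$ or $R'$ lowers the curvature of the corresponding root. By \eqref{eq:tip}, the other vertices contribute at most $-2+1$. The total is at most $5$, contrary to \eqref{eq:euler}.
\end{proof}

\begin{lemma}\label{lem:goodtip}
Let $zz'$ be a spine with tips $s_1,s_2,s_3$, and let $W_{ij}$ be the set of common neighbors of $s_i$ and $s_j$ other than $z,z'$. The tips can be numbered so that there are no distinct vertices $w\in W_{12}$ and $w'\in W_{13}$.
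\end{lemma}

\begin{proof}
Suppose not. By Hall's theorem, either there are three distinct vertices $w_{ij}\in W_{ij}$, or two vertices $w,w'\notin\{z,z'\}$ are adjacent to all three tips. In the second case $\{z\}$, $\{z'\}$, $\{s_1,w\}$, $\{s_2,w'\}$, $\{s_3\}$ form a $K_5$-minor on seven vertices. Any component of the rest of $G$ completes it to a $K_6$-minor.

In the first case $\{z\}$, $\{z'\}$, $\{s_1,w_{12}\}$, $\{s_2,w_{23}\}$, $\{s_3,w_{13}\}$ form a $K_5$-minor on a set $U$ of eight vertices. A component of $G-U$ is adjacent to at least seven of them, but not to all five branch sets. So it misses $z$ or $z'$, say $z'$. Then $U\setminus\{z'\}$ is a $7$-separator, and $zs_1$ contradicts Lemma~\ref{lem:cut}.
\end{proof}

\subsection{Cliques and special squares}

\begin{lemma}\label{lem:cliques}
Let $m_0$ be the number of edges lying in a $K_4$, and let $V_K$ be the set of vertices of degree seven lying in a $K_4$. Then $m_0+\frac12\sum_{v\in V_K}\sigma(v)\le20$.
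\end{lemma}

\begin{proof}
The graph $G$ has no $K_5$-subgraph, as the rest of $G$ would be a sixth branch set. Since $t\le3$, each $K_4$ therefore shares a triangle with at most one other $K_4$. As $G$ is not apex, Lemma~\ref{lem:rst} shows that all copies of $K_4$ lie in at most two subgraphs, each isomorphic to $K_4$ or $K_5^-$.

If $vv'$ is a spine, then by \eqref{eq:tip} neither $v'$ nor any tip of $vv'$ lies in a triangle of $G[N(v)]$. So $\sigma(v)\le1$ for $v\in V_K$, and $\sigma(v)=0$ if $v\in V_K$ has degree four in a $K_5^-$. A $K_4$ thus contributes at most $6+2$ to the sum, and a $K_5^-$ at most $9+1$.
\end{proof}

\begin{theorem}\label{thm:three}
The graph $G$ does not contain three disjoint sets, each consisting of a special square and one of its hubs.
\end{theorem}

\begin{proof}
Suppose that $Q_1,Q_2,Q_3$ are such sets. Let $Q_i$ consist of a square $x_ia_iw_ib_i$ and a hub $c_i$ adjacent to $a_i,x_i,b_i$. Put $P_i=\{a_i,w_i,b_i\}$. Contracting either $a_iw_i$ or $w_ib_i$ turns $Q_i$ into a $K_4$.

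\emph{Step 1. The obstruction.}
For each $i$, add a new vertex $d_i$ with neighborhood $P_i$. Consider good paths for the six sets $Q_i$ and $\{d_i\}$. Nine disjoint good paths would have all eighteen of these vertices as ends. Three of them would be edges from $d_i$ to $P_i$, and any two of the other six would have ends in a common $Q_i$. In each $Q_i$, contract the mate of $d_i$ onto a neighbor in $P_i$. The six paths then give a $K_6$-minor. So Lemma~\ref{lem:paths} applies with $k=9$.

Define an \emph{obstruction} to consist of a set $W\subseteq V(G)$, disjoint \emph{blocks} $Y_1,\dots,Y_m\subseteq V(G)\setminus W$, and disjoint sets $A_1,A_2,A_3\subseteq V(G)\setminus W$ with $A_i\supseteq Q_i\setminus W$, such that the following hold.
\begin{itemize}
\item Every vertex of $G-W$ lies in a block or in some $A_i$. Every edge of $G-W$ lies inside a block or inside some $A_i$.
\item Each index $i$ with $P_i\subseteq W$ is called \emph{cut}. Each other index is declared either \emph{free}, or \emph{tied} to a block $Y_j\supseteq P_i\setminus W$.
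\item Let $X_j=Y_j\cap(A_1\cup A_2\cup A_3)$, let $\tau_j$ indices be tied to $Y_j$, and let $f$ indices be free. Then the \emph{cost} $|W|+f+\sum_j\lfloor(|X_j|+\tau_j)/2\rfloor$ is at most $8$.
\end{itemize}
Lemma~\ref{lem:paths} provides an obstruction. Indeed, delete $W$ and all edges inside the sets $Y_j$. For $i=2,3$, let $A_i$ be the union of the components meeting $Q_i$, and put the other vertices of $V(G)\cap\bigcup_jX_j$ in $A_1$. An index that is not cut is free if $d_i\in W$, and is otherwise tied to the block containing $d_i$. Finally delete the vertices $d_i$.

Choose an obstruction with $\sum_j|Y_j|^2$ minimum. We claim that every block meets all of $A_1,A_2,A_3$. Suppose that $Y_j$ misses $A_3$. For $i=1,2$, let $k_i=|Y_j\cap A_i|$, and let $\theta_i$ be $1$ if $i$ is tied to $Y_j$ and $0$ otherwise. We may assume that $k_1+\theta_2\le k_2+\theta_1$. Move $Y_j\cap A_1$ to $W$, put the rest of $Y_j$ in $A_2$, declare $2$ free if $\theta_2=1$, and discard the block. The cost does not increase, contrary to our choice.

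Put $p=|W|$ and $B=\sum_j|X_j|$. Let $N_i$ consist of $W$ and the vertices of $A_i$ in blocks, so that $|N_i|\ge p+m$. If $\tau$ indices are cut, then the bound on the cost gives $\tau\le2$ and
\begin{equation}\label{eq:cost}
2p+B\le13+\tau-f+m.
\end{equation}
Call $i$ \emph{thin} if $A_i\subseteq N_i$. In that case $N_i\supseteq Q_i\cup W$. If $i$ is not thin, then $N_i$ separates $A_i\setminus N_i$ from a vertex of another $Q_k$, so $|N_i|\ge7$.

\emph{Step 2. No index is cut.}
Suppose that $1$ is cut and $3$ is not. Then $|N_2|,|N_3|\ge7$, with strict inequality for a thin index. By \eqref{eq:cost},
\[
|N_2|+|N_3|\le 13+\tau-f-(|N_1|-p-m).
\]
If $\tau=2$ and $3$ is tied, then $N_3\supseteq P_1\cup P_2\cup P_3$, which violates this inequality. So $\tau-f\le1$. It follows that $|N_2|=|N_3|=7$, that neither $2$ nor $3$ is thin, and that each block contains exactly one vertex of $A_1$.

Every block is connected. Suppose instead that $Y_j$ has a partition into nonadjacent nonempty sets $Y',Y''$. If no tied $P_i$ meets both, we can split the block at no cost. If two do, then $w_2,w_3\in W$, and $|N_2|=7$ forces $p=5$ and $m=1$. Then $|N_1|=6$, so $1$ is thin and $N_1\supseteq Q_1\cup\{w_2,w_3\}$, which is impossible. So exactly one tied $P_i$ meets both, each in one vertex. Let $s'$ be $|X_j\cap Y'|$ plus the number of other tied sets $P_k$ meeting $Y'$, and define $s''$ similarly. If both are odd, split the block and declare $i$ free. If $s'$ is even, say, split the block, move $P_i\cap Y'$ to $W$, and tie $i$ to $Y''$. Neither operation increases the cost, a contradiction.

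Call the blocks and the vertices of $W$ \emph{columns}. For $i=2,3$, let $D_i$ be a component of $G[A_i\setminus N_i]$. Each column is connected, contains exactly one vertex of $N_1$, and is adjacent to $D_2$ and $D_3$. There are two disjoint paths from $x_1,c_1$ to $N_1\setminus P_1$ with all other vertices in $A_1\setminus N_1$. They are trivial if $1$ is thin, and otherwise are given by Menger's theorem in $G-P_1$. Extend each path by the column at its end. With $\{a_1,w_1\}$ and $\{b_1\}$, these two sets form a $K_4$-minor whose branch sets are all adjacent to $D_2$ and $D_3$. If $|N_1|\ge6$, a further column joins $D_2$ to $D_3$ and we have a $K_6$-minor.

So $N_1=Q_1$, and some block $Y_j$ contains at least two vertices of $A_2$. Let $y$ be its vertex in $A_1$. Let $J$ be obtained from $G[Y_j\cup D_2\cup D_3]$ by contracting $D_2$ and $D_3$. A $K_3$-minor of $J$ rooted at $y,D_2,D_3$ would form a $K_6$-minor with the other three branch sets. So Lemma~\ref{lem:k3} gives a vertex $s$, and $s\in Y_j$ because $Y_j$ is connected. The component of $J-s$ containing $D_2$ has no vertex of $A_1\cup A_3$. Hence $(N_2\setminus Y_j)\cup\{s\}$ separates $D_2$ from $D_3$ in $G$. This set has at most six vertices, a contradiction.

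\emph{Step 3. Conclusion.}
Now $\tau=0$. For a thin index $i$, put $h_i=|A_i\setminus Q_i|$. Since every block meets $A_i$, we have $m\le3+h_i$ if $i$ is tied, and $m\le5+h_i$ if $i$ is free.

If two indices are not thin, then $2p+B\ge14+m$, contrary to \eqref{eq:cost}. If only $3$ is not thin, then $2p+B\ge17+h_1+h_2$, so $m\ge4+f+h_1+h_2$. This forces $1$ and $2$ to be free, and then $m\ge6+h_1$, a contradiction.

So all indices are thin. Put $h=h_1+h_2+h_3$ and $p'=|W\setminus(Q_1\cup Q_2\cup Q_3)|$. Then $p+B=15+h+p'$, so $m\ge2+p+f+h+p'$. On the other hand, $3m\le9+h+2f$. Hence $p'=0$ and $p+h\le1$. Thus $|N_i|\le6$ for all $i$, and $|N_i|=5$ for some $i$.

Suppose that $|X_j|+p\le6$ for some $j$. Then $Y_j=X_j$ by $7$-connectivity, so $N[v]\subseteq N_i\cup X_j$ for $v\in X_j\cap A_i$. If $|X_j|=3$, this gives a vertex of degree at most six. If $|X_j|\ge4$, then two vertices of $X_j$ lie in the same $A_i$, and they contradict \eqref{eq:eleven}.

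So $|X_j|\ge7-p$ for all $j$. As $B\le16$, we get $m\le2$, and hence $m=2$ and $p=h=0$. For each $i$, delete the smaller of $Q_i\cap Y_1$ and $Q_i\cap Y_2$. We delete at most six vertices, and they separate the rest of $Y_1$ from the rest of $Y_2$. This contradiction completes the proof.
\end{proof}

\begin{lemma}\label{lem:packing}
A family of disjoint special squares has at most $6+\frac13\sum_{d(v)\ge8}(d(v)-8)$ members.
\end{lemma}

\begin{proof}
Add one hub to each square. A vertex $v$ lying in $k$ of the resulting sets has degree at least $3k-1$, so $k-3\le(d(v)-8)/3$. After discarding at most $\frac13\sum_{d(v)\ge8}(d(v)-8)$ sets, every vertex lies in at most three.

Every nonempty subfamily now has a member meeting at most two others. This is clear if some square contains no hub of the subfamily. Otherwise the hubs are distinct and each square contains exactly one, and the claim is again clear. So the sets can be split into three classes of pairwise disjoint sets. By Theorem~\ref{thm:three}, each class has at most two members.
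\end{proof}

\section{Finding a $K_6$-Minor}\label{sec:minor}

The \emph{gain} of a matching $M$ is $\sum_{f\in M}(3-t(f))$ minus the number of conflicting pairs. By Lemma~\ref{lem:contract}, and Lemma~\ref{lem:mader} applied to $G/M$, every matching satisfies
\begin{equation}\label{eq:gain}
\operatorname{gain}(M)\le 4n-10-e(G)=\frac{n-\xi}{2}-10.
\end{equation}
We will find a matching that violates this inequality. It will use no spine, so we first find compensation at the ends of the spines.

\subsection{The ends of spines}

\begin{definition}[Light edge]
An edge $e$ is \emph{light} if either
\begin{itemize}
\item $t(e)=0$, and $e$ does not lie in three pairwise independent special squares; or
\item $t(e)=1$, and $e$ lies neither in two independent ordinary squares nor in two independent special squares.
\end{itemize}
A triangle is \emph{usable} if none of its edges is a spine.
\end{definition}

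\begin{lemma}\label{lem:pay}
Let $z$ have degree seven and lie in no $K_4$, and suppose that $\sigma(z)\ge1$. Then one of the following holds.
\begin{itemize}
\item[(i)] For some $j\le\sigma(z)$, we can choose $j$ usable triangles containing $z$ and $\sigma(z)-j$ light edges incident with $z$. Moreover, if $j<\sigma(z)$, then all usable triangles containing $z$ are chosen, and every edge at $z$ that has at most one tip and lies in an unstable square is light.
\item[(ii)] $\sigma(z)=1$, and $z$ is a tip of a spine that has an end of degree at least eight.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:tip}, $3\sigma(z)\le2(7-\sigma(z))$, so $\sigma(z)\le2$. We begin with a claim used in both cases.

\emph{Claim. Let $s$ be a tip of a spine $zz'$ with $t(zs)=1$. Let $zsws'$ be a special square in which $s'$ is not a tip of $zz'$. Then $s'$ has a neighbor $c$ such that $zswc$ is a square.}

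Let $c$ be a hub. By Lemma~\ref{lem:spine}(b), it is not adjacent to both $s$ and $s'$. So it is adjacent to $z$, to $w$, and to exactly one of $s,s'$. If it is adjacent to $s$, then $c=z'$ and $s'w$ is a fourth connector of $zz'$, contrary to Lemma~\ref{lem:connectors}. This proves the claim.

\emph{Case 1: $\sigma(z)=1$.}
Let $zz'$ be the spine. We may assume that (ii) fails and that no usable triangle contains $z$. So for each triangle $zxy$ avoiding $z'$, the edge $xy$ is a spine whose ends have degree seven. By Lemma~\ref{lem:spine}(a), neither $x$ nor $y$ is a tip of $zz'$. Hence $t(zs)=1$ for each tip $s$ of $zz'$.

Lemma~\ref{lem:spine}(c), applied to $zz'$ or to such a spine $xy$, shows that no edge at $z$ with one tip lies in two independent ordinary squares. By Lemmas~\ref{lem:connectors} and~\ref{lem:unstable}(a), the last condition of (i) follows.

Let $s=s_1$ be the tip given by Lemma~\ref{lem:goodtip}. It remains to show that $zs$ is light. Suppose that $zsws'$ and $zsw's''$ are independent special squares. By the choice of $s$, we may assume that $s'$ is not a tip of $zz'$. Let $c$ be given by the claim. It is not a tip of $zz'$, as it lies in the triangle $zs'c$. By \eqref{eq:path} for the path $wsz$, we have $t(sw)\le1$. Apply Lemma~\ref{lem:onerung} to the path $zsw$, the common neighbors $s',c$, the tip $z'$ and the rung $s''w'$. It gives $s''=c$. Then $w$ and $w'$ are common neighbors of $s$ and $c$, contrary to Lemma~\ref{lem:spine}(b).

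\emph{Case 2: $\sigma(z)=2$.}
Let $zz_1,zz_2$ be the spines and $S_1,S_2$ their sets of tips. Both sets lie in the $5$-set $S=N(z)\setminus\{z_1,z_2\}$, so they intersect. Every square containing $z$ has both neighbors of $z$ in $S$. Lemma~\ref{lem:onerung}, applied to the path $zxz_i$, gives:
\begin{itemize}
\item[(Q)] if $x\in S_i$, $t(zx)=2$, and $zxwx'$ is a square, then $x'\in S_i$.
\end{itemize}
We show that every edge $zs$ with $t(zs)\le1$ is light.

First let $s\in S_1$; the case $s\in S_2$ is symmetric. Then $s\notin S_2$. By Lemma~\ref{lem:spine}(c), we need only consider special squares $zsws'$. Suppose that $s'\notin S_1$, and let $c$ be given by the claim. By (Q), neither $s'$ nor $c$ lies in $S_2$. So $s'\notin S_1\cup S_2$, and therefore $S=S_2\cup\{s,s'\}$. This leaves no room for $c$. Hence $s'\in S_1$, and $s'\notin S_2$ by (Q). There is at most one such vertex other than $s$, so $zs$ is light.

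Next let $s\notin S_1\cup S_2$, and let $zsws'$ be a square. Now $|S_1\cap S_2|\ge2$, and $s'\notin S_1\cap S_2$ by (Q). So there are at most two candidates for $s'$. If $t(zs)=1$, then the tip of $zs$ is one of these candidates, and it is excluded because squares are induced. Again $zs$ is light.

Let $k$ be the number of edges of $G[S]$. None of them meets $S_1\cap S_2$. By Lemma~\ref{lem:spine}(a), each one that meets $S_1\cup S_2$ forms a usable triangle with $z$. If an edge of $G[S]$ misses $S_1\cup S_2$, then $S_1=S_2$ and $k=1$, and its ends give two light edges at $z$. Otherwise $z$ lies in exactly $k$ usable triangles. If $k\le1$, then $\sum_{s\in S}(2-t(zs))=4-2k$ shows that there are at least $2-k$ light edges at $z$. In all cases (i) holds.
\end{proof}

\subsection{The matching}

Call a vertex \emph{paid} if Lemma~\ref{lem:pay} applies to it and (i) holds, and fix its choices. Assign each other vertex covered by that lemma to a vertex of degree at least eight as in (ii). For $d(v)\ge8$, let $\zeta(v)$ be the number of vertices assigned to $v$. By \eqref{eq:tip},
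\begin{equation}\label{eq:zeta}
\zeta(v)\le\min\{3\sigma(v),\,d(v)-\sigma(v)\}.
\end{equation}
Put $\varepsilon(v)=\max\{0,\,d(v)-\sigma(v)-7\}$ for every vertex $v$.

Let $G'$ be obtained from $G$ by deleting all spines. For an edge $e$ of $G'$, let $g(e)=0$ if $t(e)=3$, let $g(e)=3/2$ if $e$ was chosen as a light edge by exactly one end, and let $g(e)=1$ otherwise. Let $\gamma$ be the maximum $g$-weight of a matching of $G'$.

\begin{lemma}\label{lem:weight}
We have
\[
7\gamma\ \ge\ e(G)-\frac{101}{4}-\frac12\sum_{d(v)\ge8}\bigl(3\varepsilon(v)+\sigma(v)+\zeta(v)\bigr).
\]
\end{lemma}

\begin{proof}
We define weights $\mu$ on $E(G')$. Start with $\mu=1$. For each triangle $zss'$ chosen by a paid vertex $z$, add $1/2$ to $\mu(zs)$ and $\mu(zs')$, and subtract $1/2$ from $\mu(ss')$. For each light edge chosen by both ends, add $1$ to its weight.

An edge of $G'$ with three tips lies in a $K_4$. So every edge of $G'$ has at most two paid tips, and $\mu\ge0$. The total weight at each vertex $v$ is at most $7+\varepsilon(v)$. An edge with $g=0$ has weight at most $1$. A light edge chosen by $z$ has weight at least $1$, because if it is lowered, then its unique triangle is usable and is also chosen by $z$.

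Deleting the spines costs $1/2$ for each end of a spine, and each choice of a paid vertex restores $1/2$. By Lemma~\ref{lem:cliques},
\begin{equation}\label{eq:primal}
\sum_e g(e)\mu(e)\ \ge\ e(G)-20-\frac12\sum_{d(v)\ge8}\bigl(\sigma(v)+\zeta(v)\bigr).
\end{equation}

Let $U$ be a set of odd size with $3\le|U|\le n-7$. We claim that the edges leaving $U$ have total weight at least $7$. None of our modifications lowers this total, so it suffices to find seven edges of $G'$ leaving $U$. A spine leaving $U$ lies in three triangles, and each of these contains an edge of $G'$ that leaves $U$ and has at most two tips. If $|U|\le5$, then at least $15$ edges of $G$ leave $U$, and so at least $9$ of them are in $G'$. If $|U|\ge7$, Menger's theorem gives seven disjoint edges of $G$ leaving $U$. If $i$ of them are spines, their triangles supply at least $3i/2$ further edges of $G'$. This proves the claim.

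Write $\mu[U]$ for the total weight of the edges inside $U$. Then
\[
2\mu[U]\le7(|U|-1)+\sum_{v\in U}\varepsilon(v)
\]
for odd $|U|$ with $3\le|U|\le n-7$. For larger $U$, the same holds with $7$ added on the right.

Take an optimal solution $(\pi,\lambda)$ for $G'$ and $g$ as in the last sentence of Lemma~\ref{lem:edmonds}. Among the optimal solutions using no other sets $U$, choose one minimizing $\sum_U\lambda_U$. If $\lambda_U>0$ and $v\in U$, then some edge at $v$ inside $U$ satisfies its constraint with equality. Otherwise we could lower $\lambda_U$ by a small $\eta$ and raise $\pi$ by $\eta/2$ on $U\setminus\{v\}$. Applying this to the smallest such $U$ containing $v$, we get
\[
\pi_v+\sum_{U\ni v}\lambda_U\le\frac32 .
\]
If there is no such $U$, the same bound holds by optimality. As $n\ge20$, the sets with $\lambda_U>0$ and $|U|>n-7$ are nested, so their values $\lambda_U$ sum to at most $3/2$. Therefore
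\[
\sum_e g(e)\mu(e)\le\sum_v\pi_v\bigl(7+\varepsilon(v)\bigr)+\sum_U\lambda_U\,\mu[U]\le7\gamma+\frac32\sum_v\varepsilon(v)+\frac72\cdot\frac32 .
\]
Together with \eqref{eq:primal}, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:realgain}
Some matching of $G$ has gain at least $\gamma-6-\frac13\sum_{d(v)\ge8}(d(v)-8)$.
\end{lemma}

\begin{proof}
Let $M$ be a matching of $G'$ of weight $\gamma$. Give each $f\in M$ the \emph{value} $g(f)$. If the value is $3/2$, call the end that chose $f$ its \emph{owner}.

Suppose that $e,f\in M$ are opposite edges of an ordinary square and $t(e)=2$. Replace them by the other two edges of the square. By Lemma~\ref{lem:unstable}(b), each new edge has at most one tip. If $f$ had an owner $z$, then the new edge at $z$ is light by Lemma~\ref{lem:pay}(i), and we give it owner $z$ and value $3/2$. Any other new edge gets value $1$. The total value is unchanged, and $M$ has fewer edges with two tips. We repeat this for as long as possible. In the end, the total value is still $\gamma$, every edge of value $3/2$ is light, and every conflict involving an edge with two tips comes from a special square.

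Let $\Phi$ be the graph with vertex set $M$ in which two edges are adjacent if they are opposite in a special square. For $f\in M$, let $q(f)\le3-t(f)$ be its number of conflicts. Let $\delta(f)$ be its value minus $3-t(f)-q(f)/2$. Then
\[
\operatorname{gain}(M)=\gamma-\sum_{f\in M}\delta(f).
\]
We claim that $\delta(f)\le1-d_\Phi(f)/2$, and that $\delta(f)\le0$ if $d_\Phi(f)=0$.
\begin{itemize}
\item If $t(f)=3$, then $\delta(f)=q(f)=0$.
\item If $t(f)=2$, then $q(f)=d_\Phi(f)\le1$ and $\delta(f)=d_\Phi(f)/2$.
\item If $t(f)=1$ and the value is $1$, then $d_\Phi(f)\le2$ and $\delta(f)\le0$.
\item If $t(f)=1$ and the value is $3/2$, then $d_\Phi(f)\le1$ and $q(f)\le d_\Phi(f)+1$, so $\delta(f)\le d_\Phi(f)/2$.
\item If $t(f)=0$ and the value is $1$, then $\delta(f)\le-1/2$.
\item If $t(f)=0$ and the value is $3/2$, then $d_\Phi(f)\le2$ and $\delta(f)\le0$.
\end{itemize}
This proves the claim.

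So $\delta$ sums to at most $1$ over each component of $\Phi$, and is at most $0$ at each isolated vertex. Choosing one edge from each nontrivial component of $\Phi$ gives a family of disjoint special squares. Lemma~\ref{lem:packing} now completes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
Every $7$-connected graph has a $K_6$-minor.
\end{theorem}

\begin{proof}
Suppose that $G$ is a counterexample, and keep the notation above. We first check that every vertex of degree $d\ge8$ satisfies
\begin{equation}\label{eq:high}
\frac12(3\varepsilon+\sigma+\zeta)+\frac73(d-8)\le4(d-7).
\end{equation}
If $\varepsilon=0$, then by \eqref{eq:zeta} the first term is at most $d/2$. Otherwise $\varepsilon=d-\sigma-7$, and \eqref{eq:zeta} gives $\zeta\le\frac34\cdot3\sigma+\frac14(d-\sigma)=2\sigma+d/4$. The first term is then at most $\frac32(d-7)+d/8$. In both cases \eqref{eq:high} follows from $d\ge8$.

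The right-hand sides of \eqref{eq:high} sum to $4\xi$, and $e(G)-4\xi=7(n-\xi)/2$. So Lemmas~\ref{lem:weight} and~\ref{lem:realgain} give a matching $M$ with
\[
7\operatorname{gain}(M)\ \ge\ \frac{7(n-\xi)}{2}-\frac{101}{4}-42\ >\ \frac{7(n-\xi)}{2}-70 .
\]
This contradicts \eqref{eq:gain}.
\end{proof}

\section*{Concluding remarks}

Theorem~\ref{thm:main} shows that the largest connectivity of a graph with no $K_6$-minor is exactly six. It does not prove Conjecture~\ref{conj:jorgensen}, which describes the graphs attaining this value. A single matching cannot be enough for that problem. In a $6$-regular triangulation of the torus every edge has at least two tips, so a matching has gain at most $n/2$, while contradicting Mader's bound would require gain close to $n$.

The conjecture that minimum degree seven forces a $K_6$-minor also remains open. Inequalities \eqref{eq:dense} and \eqref{eq:gain} need only the minimum degree. Connectivity is used to control the pockets of a book, to link cliques and special squares, and to bound the edge cuts in Lemma~\ref{lem:weight}. A natural next step is to carry out these arguments for $6$-connected graphs of minimum degree seven.

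\end{document}
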